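# Central elements of every even degree in the homotopy Lie algebra of a local ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been an open question since the 1980s whether the centre of the homotopy Lie algebra of a commutative noetherian local ring lies in degrees 1 and 2. We show that it need not. Over any field of characteristic zero, every positive even degree occurs.

## 1. Introduction

Let $R$ be a commutative noetherian local ring with residue field $k$. The Yoneda algebra $\operatorname{Ext}_R(k,k)$ is the enveloping algebra of a graded Lie algebra $\pi^*(R)$, the *homotopy Lie algebra* of $R$. If $R=S/(f)$, with $f$ a regular element in the square of the maximal ideal of $S$, then $f$ determines a central element of $\pi^2(R)$. The following question goes back to Jacobsson [J] and to Avramov and Halperin [AH]; see also [A2, §4].

> Is the centre of $\pi^*(R)$, or more strongly its radical, always concentrated in degrees 1 and 2?

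**Previous results.** The best general theorem is due to Félix, Halperin, Jacobsson, Löfwall and Thomas [FHJLT]: the radical, and hence the centre, is finite-dimensional. The centre lies in degrees at most 2 for complete intersections, for Golod rings, and for the rings of small codepth or linking number treated in [A2].

Later work concerns degree 2. It includes results of Löfwall [L], Iyengar [I] and Dupont [D], and Briggs's proof of Vasconcelos' conjecture [B]. Briggs, Grifo and Pollitz [BGP] show that central elements of degree 2 come from deformations for monomial rings, and announce, with Walker, that this fails in general. To my knowledge, no nonzero central or radical element of degree greater than 2 was known.

We answer both forms of the question negatively.

**Theorem A.** *Let $k$ be a field of characteristic zero and let $d\ge3$ be odd. There is a complete noetherian local $k$-algebra $R'$, with residue field $k$, such that*
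$$\pi^*(R')\cong \mathfrak g\times k\zeta,\qquad \deg\zeta=d+1,$$
*as graded Lie algebras. In particular, $\zeta$ is a nonzero central element.*

Taking completed tensor products of these rings and copies of $k[x]/(x^2)$ gives more: every finite-dimensional vector space graded by positive even integers embeds in the centre of some $\pi^*(R)$. The rings constructed for Theorem A have positive dimension. We make no claim about artinian rings, graded rings, or positive characteristic.

**Method.** One step resembles the construction of Chirvasitu, Kanda and Smith [CKS]. They omit one defining relation from an algebra and keep it as a central (or normal) element $\Omega$ of a larger algebra $D$, so that the original algebra is $D/(\Omega)$.

We consider a relation $\Omega$ of homological degree $d-1$ in a dg algebra $\mathcal D$. Imposing the relation gives $\mathcal D[h\mid\partial h=\Omega]$, and the class dual to $h$ is central of degree $d+1$. When $\mathcal D$ has bounded homology, however, this dg algebra has higher homology, so it is not a ring. Section 4 removes that homology by a square-zero extension that preserves centrality. The modules needed for the extension are built in Section 3.

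## 2. Conventions and quoted results

Throughout, $\operatorname{char}k=0$, $d\ge3$ is odd, and $n=3d$. Complexes are graded homologically and dg algebras are graded-commutative. We write $k\langle h\rangle$ for the exterior algebra on one generator of degree $d$.

**(F1)** [A1; A3, §§7, 10; AH] The Lie algebra $\pi^*$ is also defined for non-negatively graded local dg $k$-algebras of finite type. It is invariant under quasi-isomorphisms and takes tensor products to direct products. Suppose $F=k[[w]][\Xi]$ is free on variables $w$ of degree 0 and $\Xi$ of positive degrees, with $\partial\Xi\subseteq(w,\Xi)^2$. Then $\pi^{i+1}(F)$ is dual to the span of the variables of degree $i$, and the bracket is dual to the quadratic part of $\partial$.

**(F2)** [EFW] For integers $d_0<\dots<d_n$ there is a nonzero $GL_n$-equivariant graded $k[y_1,\dots,y_n]$-module of finite length whose minimal free resolution has its $i$-th term generated in degree $d_i$.

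**(F3)** [FR; IQS] Let $O\subseteq\operatorname{Hom}_k(T,B)$ be a subspace, with $\dim T=\dim B<\infty$. If $\dim OW\ge\dim W$ for every subspace $W\subseteq T$, then $O\otimes\operatorname{Mat}_r(k)$ contains an isomorphism $T^r\to B^r$ for some $r\geq1$.

**(F4)** (Acyclicity lemma [PS]) Let $0\to M_s\to\dots\to M_0$ be a complex of finite modules over a noetherian local ring. If $\operatorname{depth}M_i\ge i$ and $H_i$ has finite length for all $i>0$, then $H_i=0$ for all $i>0$.

## 3. Koszul homology that is free over a class of degree $d$

Let $P=k[y_1,\dots,y_n]$ and $\mathfrak n=(y_1,\dots,y_n)$. Let $V$ have basis $x_1,\dots,x_n$, put $\Lambda=\bigwedge V$, and let $\iota_i=\partial/\partial x_i$. For a $P$-module $M$, let $K(M)=\Lambda\otimes M$ be the Koszul complex, with differential $\partial_K=\sum y_i\iota_i$ and homology $H(M)$. The group $GL(V)$ acts on $P$ through $x_i\leftrightarrow y_i$.

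**Theorem B.** *There are an integer $\rho\ge3$, a finite-dimensional commutative local $P$-algebra $A$, an ideal $\mathfrak c\subset A$ and a cycle $\eta\in K_d(\mathfrak c)$ such that*

1. *$A/\mathfrak c=P/\mathfrak n^\rho$, and $\mathfrak n^\rho\mathfrak c=\mathfrak n^{\rho+1}A=\mathfrak c^3=0$;*
2. *$H(A)$ is a free $k\langle h\rangle$-module, where $h$ acts as $\eta$.*

### 3.1 Pieces

Let $M$ be a finite-dimensional $P$-module killed by a power of $\mathfrak n$. Put
$$\operatorname{top}M=M/\mathfrak nM,\qquad s(M)=\operatorname{soc}(M)\cap\mathfrak nM.$$
Let $B(M)$ be the image of $\Lambda\otimes s(M)$ in $H(M)$, and let $T(M)=H(M)/B(M)$. Call $M$ a *piece* if

* the natural map $T(M)\to\Lambda\otimes\operatorname{top}M$ is injective, and
* $B_i(M)=0$ for $i<d$, and $T_j(M)=0$ for $j>2d$.

Direct sums of pieces are pieces. For a piece define
$$v_M(z)=\sum_{j=0}^{2d}\big(\dim T_j(M)-\dim B_{j+d}(M)\big)z^j .$$
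Since $d$ is odd and $K(M)$ has Euler characteristic zero, $v_M(-1)=0$. Let $\mathcal L$ be the additive monoid of all the $v_M$.

For $d-1\le p\le 2d$ and $m\ge1$, let $E(p,m)$ be a module as in (F2) with degree sequence
$$(0,1,\dots,p,\ m+p+1,\dots,m+n).$$
It is generated in degree 0 and its socle lies in degree $m$. For $i\le p$, its homology $H_i$ is a subspace of $\Lambda^i\otimes E(p,m)_0$. For $i>p$, it is a quotient of $\Lambda^i\otimes E(p,m)_m$. So $E(p,m)$ is a piece, with $T=H_{\le p}$ and $B=H_{>p}$.

**Lemma 1.** *For every piece $M$, some positive multiple of $-v_M$ is a sum of polynomials $v_{E(p,m)}$. Hence $\mathcal L$ is a group.*

*Proof.* Let $\mathcal V$ be the space of real polynomials of degree at most $2d$ that vanish at $-1$. It suffices to show that the $v_{E(p,m)}$ generate $\mathcal V$ as a convex cone. For this we show that every nonzero linear functional on $\mathcal V$ takes both signs on them.

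Fix $p$, put $q=n-1-p$, and let $\beta_i$ be the Betti numbers of $E(p,m)$. Set
$$f(t)=\sum_{i\le p}(-1)^i\beta_it^i,\qquad g(t)=\sum_{i>p}(-1)^i\beta_it^{i-p-1}.$$
Then $v_{E(p,m)}(-t)=f+t^{p+1-d}g$. Since the module has finite length, $(t-1)^n$ divides $f+t^{m+p+1}g$. Also $(-1)^pf(1)>0$, since this number is the rank of the $(p+1)$-st differential of the resolution.

Substitute $t=1+x/m$. The divisibility becomes a system of $n$ linear equations in the $n+1$ coefficients of $f(1+x/m)$ and $g(1+x/m)$. As $m\to\infty$, the system tends to
$$f_\infty+e^xg_\infty\equiv0\pmod{x^n},\qquad \deg f_\infty\le p,\quad\deg g_\infty\le q.$$
The solution space of the limit system is one-dimensional. It is spanned by the classical Padé approximant
$$f_\infty=\sum_r\binom pr\frac{(n-1-r)!}{(n-1)!}x^r,\qquad g_\infty=-\sum_r\binom qr\frac{(n-1-r)!}{(n-1)!}(-x)^r .$$
So the solutions for finite $m$, divided by $f(1)$, converge to this one.

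Let $c_r(v)$ be the coefficient of $(t-1)^r$ in $v(-t)$. It follows that $c_r(v_{E(p,m)})/(m^r|f(1)|)$ converges to a positive multiple of
$$(-1)^p\Big[\binom pr-(-1)^r\binom qr\Big].$$
For $p=d-1$ and $1\le r\le2d$, this number has sign $(-1)^{r+1}$. It has sign $(-1)^r$ for $p=d$ and $1\le r<2d$, and also for $p=r=2d$. So both signs occur for each $r$.

A nonzero functional on $\mathcal V$ has the form $\sum_{r=1}^{r_0}\alpha_rc_r$ with $\alpha_{r_0}\neq0$ and $r_0\le 2d$. For these choices of $p$ its last term dominates as $m\to\infty$, so it takes both signs. ∎

Let $E=E(d-1,1)$ and $E'=E\otimes E_1^*$, a direct sum of copies of $E$. Let $\sigma\in E_1\otimes E_1^*=E'_1$ be the identity element. Then
$$\Lambda^i\otimes k\sigma\to H_i(E')\ \text{ is zero for } i<d \text{ and injective for } i\ge d.\tag{1}$$
Indeed, for $d\le i\le n$ it is a nonzero equivariant map out of an irreducible representation.

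For $0\le j<d$ and $r\ge1$, put $X=P/(y_1,\dots,y_j)$, $Z=X/\mathfrak n^{r+1}X$ and $S=Z_r$. Define $Z(j,r)$ by the exact sequence
$$0\to S\xrightarrow{\,w\mapsto(w,-\sigma\otimes w)\,}Z\oplus(E'\otimes S)\to Z(j,r)\to0 .\tag{2}$$

**Lemma 2.** *Each $Z(j,r)$ is a piece, and $1+z^d\in\mathcal L$.*

*Proof.* The homology of $K(X)$ is $\bigwedge(x_1,\dots,x_j)\otimes X_0$. Hence $H(Z)=\bigwedge(x_1,\dots,x_j)\oplus B(Z)$.

We have $s(Z(j,r))=E_1'\otimes S$, so $B_i(Z(j,r))=0$ for $i<d$. A cycle with coefficients in $\mathfrak nZ(j,r)$ is the sum of a cycle with coefficients in $\mathfrak nZ$ and an element of $\Lambda\otimes E'_1\otimes S$. Its class therefore lies in $B(Z(j,r))$. This proves the injectivity required of a piece.

For $r\ge0$, let $\delta_i(r)$ be the dimension of the space of cycles of $K(X)$ in $\Lambda^i\otimes X_r$. For $r\ge1$ this is the dimension of the kernel of $\Lambda^i\otimes S\to H_i(Z)$. By (1), the map
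$$\Lambda^i\otimes S\to B_i(Z)\oplus B_i(E'\otimes S)$$
is injective for $i\ge d$, and has a kernel of dimension $\delta_i(r)$ for $i<d$. The long exact sequence of (2) now shows that $T(Z(j,r))$ lies in degrees at most $d$. So $Z(j,r)$ is a piece. The same sequence gives
$$v_{Z(j,r)}=(1+z)^j+(\dim X_r)\,v_{E'}+\sum_{i<d}\delta_i(r)z^{i+1}+\sum_{i\ge d}\delta_i(r)z^{i-d}.$$

For all $r\ge0$ we have $\delta_i(r)=\sum_{l=0}^i(-1)^l\binom n{i-l}\dim X_{r+l}$. So the right side of the displayed formula is a polynomial function of $r\ge0$. Its values at $r\ge1$ lie in the group $\mathcal L$. A sufficiently high finite difference vanishes, so its value at $r=0$ lies in $\mathcal L$ as well.

Since $\delta_i(0)=\binom ji$, that value is $(1+z)^{j+1}+v_{E'}$. Thus $\mathcal L$ contains $(1+z),\dots,(1+z)^d$. As $d$ is odd, $1+z^d$ is an integer combination of these. ∎

### 3.2 Operators

For pieces $M,M'$ put
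$$O(M,M')=\Lambda^d\otimes\operatorname{Hom}_k(\operatorname{top}M,\,s(M')).$$
By exterior multiplication, each element of this space gives maps $T_j(M)\to B_{j+d}(M')$ for all $j$. For a subspace $W\subseteq T_j(M)$, let $\overline W\subseteq\Lambda^j$ be the smallest subspace with $W\subseteq\overline W\otimes\operatorname{top}M$. Then
$$O(M,M')\,W=\text{the image of }(\Lambda^d\wedge\overline W)\otimes s(M')\text{ in }B_{j+d}(M').\tag{3}$$
If $M$ is equivariant and $W\neq0$ is $GL(V)$-invariant, then $\overline W=\Lambda^j$, so (3) is all of $B_{j+d}(M')$.

**Lemma 3.** *There are an equivariant piece $M_0$ and $\Delta\in O=O(M_0,M_0)$ such that, for $0\le j\le2d$:*

* *$T_j(M_0)\ne0$, and $\Delta:T_j(M_0)\to B_{j+d}(M_0)$ is bijective;*
* *no nonzero proper subspace of $T_j(M_0)$ is stable under $\Delta^{-1}O$.*

*Proof.* By Lemma 1 there is a direct sum $M$ of modules $E(p,m)$, including $E(2d,1)$, with $v_M=0$.

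The function $W\mapsto\dim W-\dim O(M,M)W$ on subspaces of $T_j(M)$ is supermodular, so a sum of maximizers is a maximizer. The largest maximizer is therefore $GL(V)$-invariant. By (3) and $v_M=0$, the maximum is $0$. Apply (F3) for each $j$, and let $r$ be a common multiple of the resulting integers. Then $M_0=M^r$ and a generic $\Delta$ have the first property.

A subspace $W$ is stable under $\Delta^{-1}O$ exactly when $\dim OW=\dim W$, and then $OW=\Delta W$. Hence $GL(V)$ permutes the stable subspaces. Let $W$ be a minimal nonzero one.

By (3), for all $x\in V$ outside a proper subspace, the image of $(x\wedge\Lambda^{d-1}\wedge\overline W)\otimes s(M_0)$ in $B_{j+d}(M_0)$ is nonzero. For such an $x$, let $g=1+x\otimes f\in GL(V)$, with $f\in V^*$. Since $x\wedge g\tau=x\wedge\tau$ for all $\tau\in\Lambda$, that image lies in
$$OW\cap O(gW)=\Delta(W\cap gW).$$
So $W\cap gW\neq0$, and minimality gives $gW=W$.

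The stabilizer of $W$ is Zariski closed, so it contains every invertible map $1+x\otimes f$. These generate $GL(V)$. Thus $W$ is invariant, $OW=B_{j+d}(M_0)$, and $W=T_j(M_0)$. ∎

### 3.3 Proof of Theorem B

**The cycle.** Let $E''=E(d,1)\otimes H_d(E(d,1))^*$. The identity element of $H_d\otimes H_d^*$ is a nonzero invariant cycle
$$\eta=\sum_{|I|=d}x_I\otimes c_I\in\Lambda^d\otimes E''_0 .$$
Since $\Lambda^d$ is irreducible, the $c_I$ are linearly independent. Let $Y$ be their span.

**The module.** Choose finitely many pieces whose polynomials generate $\mathcal L$ as a monoid. Choose $\rho\ge3$ such that $\mathfrak n^\rho$ kills them and kills $M_0$. By Lemmas 1 and 2 there is a piece $M'$, killed by $\mathfrak n^\rho$, such that
$$A=Z(0,\rho)\oplus E''\oplus(E'\otimes\operatorname{Sym}^2Y)\oplus M'$$
has $v_A=1+z^d$. We remain free to add copies of $M_0$ to $M'$.

Let $1$ be the generator of $P/\mathfrak n^{\rho+1}\subset Z(0,\rho)$. Let $\mathfrak c$ be the sum of $E'\otimes S\subset Z(0,\rho)$ and the other three summands. Then
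$$A/\mathfrak c=P/\mathfrak n^\rho,\qquad \mathfrak n^\rho\mathfrak c=0,\qquad \mathfrak n^\rho\cdot1\subseteq s(A)\subseteq\mathfrak{nc}.$$

**The product.** Let $\mu:\operatorname{top}\mathfrak c\times\operatorname{top}\mathfrak c\to s(A)$ be symmetric and bilinear. For $p,p'\in P$ and $c,c'\in\mathfrak c$ set
$$(p\cdot1+c)(p'\cdot1+c')=pp'\cdot 1+pc'+p'c+\mu(c,c').$$
The relations above show that this is well defined. It makes $A$ a commutative associative local $P$-algebra satisfying part 1 of the theorem.

Write $\operatorname{top}\mathfrak c=Y\oplus Y'$. On $Y\times Y$ put $\mu(c,c')=\sigma\otimes cc'\in E'\otimes\operatorname{Sym}^2Y$. On $Y'\times Y'$ put $\mu=0$. The values on $Y\times Y'$ are still to be chosen.

Every class of positive degree in $H(A)$ has a representative with coefficients in $\mathfrak n^{\rho-1}\cdot1+\mathfrak c$, because $H_{>0}(P/\mathfrak n^\rho)$ is represented in the socle. Hence $T(A)=k\cdot1\oplus T'$ with $T'\subseteq\Lambda\otimes\operatorname{top}\mathfrak c$.

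Multiplication by $\eta$ sends $1$ to $\eta$ and kills $B(A)$ and $\eta$. Since $\mathfrak n^{\rho-1}$ kills $E''$, the induced map
$$D:T'/k\eta\to B(A)$$
is given by $\sum_I x_I\otimes\mu(c_I,-)$. Thus $D=D_0+\Theta$, where $D_0$ is fixed and depends only on the $Y$-component, while $\Theta\in\Lambda^d\otimes\operatorname{Hom}(Y',s(A))$ is arbitrary.

If $D$ is bijective, then multiplication by $\eta$ on $H(A)$ has kernel and image both equal to $k\eta\oplus B(A)$. This gives part 2. Since $v_A=1+z^d$, the source and target of $D$ have the same dimension in corresponding degrees. So it suffices to make $D$ injective.

**Every nonzero element of $\ker D$ has nonzero $Y'$-component.** Suppose $\kappa=\sum\tau_I\otimes c_I\in T'$ and $D\kappa=0$. Then $\kappa\in T(E'')$, so the $\tau_I$ have degree at most $d$. By (1),
$$x_J\tau_I+x_I\tau_J=0\quad\text{for all } I,J.$$
If a monomial $x_{I'}$ occurs in $\tau_I$, choose $J$ disjoint from $I\cup I'$, which is possible since $n=3d$. The equation forces $I\subseteq I'$, so $I'=I$. Thus $\tau_I=\lambda_Ix_I$ for scalars $\lambda_I$. As $d$ is odd, $\lambda_I=\lambda_J$ for disjoint $I,J$, and hence for all $I,J$. So $\kappa\in k\eta$.

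**Shrinking the kernel.** We use an augmenting-path argument in the spirit of [IQS]. Suppose $0\neq\kappa\in\ker D$ has degree $j$. Choose a functional $\xi\ne0$ on $B_{j+d}(A)$ with $\xi D=0$.

The elements $\tau\in\Lambda^j$ for which $(\Lambda^d\wedge\tau)\otimes s(M_0)$ vanishes in $B_{j+d}(M_0)$ form a proper invariant subspace, which must be zero. So there is $\Theta_1\in\Lambda^d\otimes\operatorname{Hom}(Y',s(M_0))$ with $\Theta_1\kappa\ne0$. By (3) there is $\Theta'\in O(M_0,A)$ with $\xi\Theta'\ne0$ on $T_j(M_0)$. By Lemma 3 there are then $l\ge1$ and $\Theta_2,\dots,\Theta_l\in O(M_0,M_0)$ such that
$$\xi\Psi\kappa\ne0,\qquad\text{where }\ \Psi=\Theta'\Delta^{-1}\Theta_l\cdots\Delta^{-1}\Theta_1 .$$

Add $l$ copies of $M_0$ to $M'$, and add their tops to $Y'$. Extend $\Theta$ by the following components:

* $\Delta$ on each copy;
* $\Theta_1$ from the old $A$ to the first copy;
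* $\Theta_i$ from copy $i-1$ to copy $i$;
* $\varepsilon\Theta'$ from the last copy to the old $A$, where $\varepsilon\in k$.

Eliminating the invertible blocks $\Delta$ identifies the kernel of the new $D$ with the kernel of $D+(-1)^l\varepsilon\Psi$ on the old source. We have $D\kappa=0$, $\xi D=0$ and $\xi\Psi\kappa\ne0$. So for generic $\varepsilon$ this kernel is strictly smaller in degree $j$ and no larger in any other degree. After finitely many such steps, $D$ is injective. ∎

## 4. Splitting off the exterior factor

Put $\ell=3d-2$ and $Q=k[[a_1,\dots,a_n,t_1,\dots,t_\ell]]$, with maximal ideal $\mathfrak m$. We also write $a_{n+i}=t_i$.

**Theorem C.** *There is a module-finite local $Q$-algebra $R$, with residue field $k$, such that $R\otimes^{\mathbf L}_Qk$ is quasi-isomorphic as a dg algebra to $F\otimes k\langle h\rangle$, where $F$ is a finite-dimensional local dg algebra and $\partial h=0$.*

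Fix $A,\mathfrak c,\eta,\rho$ as in Theorem B, and let $\omega=\operatorname{Hom}_k(A,k)$. The dg $K(A)$-module $K(\omega)$ is a shift of the $k$-dual of $K(A)$. Hence $H(\omega)$ is also free over $k\langle h\rangle$.

### 4.1 Free models

For a finite-dimensional $P$-module $X$ killed by a power of $\mathfrak n$, put
$$\widetilde X=Q\otimes_kK(X),\qquad \partial=\partial_K-\sum_{i\le n}a_i^2\iota_i .$$
This is a finite free $Q$-complex with $\widetilde X\otimes_Qk=K(X)$. It is the Koszul complex of the regular sequence $(y_i-a_i^2)_{i\le n}$ on $Q\otimes_k X$. So it resolves a module $X_Q$, and $X_Q$ is finite free over $k[[t_1,\dots,t_\ell]]$. The functor $X\mapsto\widetilde X$ is exact, and takes algebras and their modules to dg algebras and dg modules.

Let $e_1,\dots,e_{n+\ell}$ be a basis of $Q^{n+\ell}$. Define a complex $G$ by
$$G_{d-r}=\textstyle\bigwedge^rQ^{n+\ell}\quad(0\le r\le d),\qquad\partial=\sum a_ie_i\wedge(-).$$
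Write $h=1\in G_d$, let $G'=G_{<d}$, and put $\Omega=\partial h\in\mathfrak mG'$.

The complex $G$ is a truncated Koszul complex. After inverting any $a_i$, it is therefore homotopy equivalent to a projective module in degree 0. The same holds for every $\operatorname{Sym}^jG$, as the characteristic is zero.

Set $\iota_i=0$ for $i>n$, and define $\gamma:G\to\widetilde{\mathfrak c}$ by
$$\gamma(e_{i_1}\wedge\dots\wedge e_{i_r})=(-1)^ra_{i_1}\cdots a_{i_r}\,\iota_{i_1}\cdots\iota_{i_r}\eta .$$
This is a chain map, because $\partial_K$ kills $\eta$ and anticommutes with the $\iota_i$. Moreover,
$$\gamma(h)=\eta,\qquad\gamma(G')\subseteq\mathfrak m\widetilde{\mathfrak c}.\tag{4}$$

### 4.2 The omitted relation

Put
$$U=P/\mathfrak n^{\rho+2},\qquad X_1=\mathfrak n^\rho/\mathfrak n^{\rho+2},\qquad X_2=U/X_1=A/\mathfrak c.$$
Both $X_i$ are $A$-modules through $A/\mathfrak c$. Consider the dg algebra and dg ideal
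$$\mathcal H=\operatorname{Sym}_QG\otimes_Q\widetilde U,\qquad \mathcal I=\operatorname{Sym}^{\ge1}G\otimes\widetilde X_1+\operatorname{Sym}^{\ge3}G\otimes\widetilde U .$$
The maps $\gamma$ and $U\to A$ define a dg algebra map $\varphi:\mathcal H\to\widetilde A$. It kills $\mathcal I$, by part 1 of Theorem B. The quotient
$$\mathcal H/\mathcal I=\widetilde U\oplus(G\oplus\operatorname{Sym}^2G)\otimes\widetilde X_2$$
has homology only in degree 0. This follows from (F4), since $G$ and $\operatorname{Sym}^2G$ have length at most $2d-1\le\ell=\operatorname{depth}(X_2)_Q$.

Let $N$ be a dg $\mathcal H/\mathcal I$-module and let $\lambda:\mathcal I\to N$ be an $\mathcal H$-linear chain map. Define the dg algebra
$$\mathcal R(\lambda)=(\mathcal H\ltimes N)/\{(x,-\lambda x):x\in\mathcal I\}.$$
It is a square-zero extension of $\mathcal H/\mathcal I$ by $N$.

Consider the two projections $p_i:G^{(i)}\to C^{(i)}$ given by
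$$p_1:G\to G/G',\qquad p_2:\operatorname{Sym}^3G\to\operatorname{Sym}^3G/\operatorname{Sym}^3G'=h\operatorname{Sym}^2G'.$$
Both $C^{(i)}$ are finite free complexes in degrees between $d$ and $\ell$. Since $\mathcal I/G\mathcal I=\bigoplus_iG^{(i)}\otimes\widetilde X_i$, the $p_i$ give a surjection
$$\lambda_0:\mathcal I\to N_0=\bigoplus_iC^{(i)}\otimes\widetilde X_i .$$
As $h^2=0$, its kernel is the ideal generated by $G'\otimes\widetilde X_1$ and $\operatorname{Sym}^3G'$. These generators do not involve $h$. Therefore
$$\mathcal R(\lambda_0)=\mathcal D[h\mid\partial h=\Omega],\qquad \mathcal D=\widetilde U\oplus(G'\oplus\operatorname{Sym}^2G')\otimes\widetilde X_2 .$$
Thus $\mathcal D$ is obtained from $\mathcal R(\lambda_0)$ by omitting the single relation $\Omega$. Since $\Omega\in\mathfrak m\mathcal D$,
$$\mathcal R(\lambda_0)\otimes_Qk=(\mathcal D\otimes_Qk)\otimes k\langle h\rangle.\tag{5}$$
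This fibre has the form we want, but $N_0$ has higher homology. We now replace $N_0$.

### 4.3 Moving homology to degree zero

For $1\le j\le\ell$ and $u\ge1$, let $L_{j,u}$ be the Koszul cochain complex over $Q$ on $t_1^{u+\ell-j},\dots,t_j^{u+\ell-j}$. It has basis elements $\epsilon_J$ of degree $-|J|$, for $J\subseteq\{1,\dots,j\}$. For $j\le0$ put $L_{j,u}=Q$.

Write $t_J=\prod_{i\in J}t_i$. The formula $\epsilon_J\mapsto t_J\epsilon_J$ defines commuting chain maps
$$L_{j,u}\to L_{j,u+1},\qquad \theta:L_{j,u}\to L_{j-1,u},$$
where $\theta(\epsilon_J)=0$ if $j\in J$.

Let $\mathcal E=(\mathcal E_j)_{j\le\ell}$ be a bounded complex whose terms are dg $Q$-modules. Let $\Gamma_u(\mathcal E)$ be the total complex of
$$\cdots\to\mathcal E_j\otimes_QL_{j,u}\xrightarrow{\ \partial\otimes\theta\ }\mathcal E_{j-1}\otimes_QL_{j-1,u}\to\cdots .$$
This is functorial in $\mathcal E$. Projection onto $\epsilon_\varnothing$ gives a surjection $\Gamma_u(\mathcal E)\to\operatorname{Tot}\mathcal E$. Modulo $\mathfrak m$, the differentials of the $L_{j,u}$ vanish, and so does $\theta(\epsilon_J)$ for $J\ne\varnothing$. Hence
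$$\Gamma_u(\mathcal E)\otimes_Qk=(\operatorname{Tot}\mathcal E\otimes_Qk)\ \oplus\ \big(\text{a direct sum of shifts of the }\mathcal E_j\otimes_Qk,\ j\ge1\big).\tag{6}$$

**Lemma 4.** *For large $u$, each $p_i$ lifts to a chain map $\hat p_i:G^{(i)}\to\Gamma_u(C^{(i)})$ such that $\hat p_i\otimes k=(p_i\otimes k,0)$ in the decomposition (6).*

*Proof.* Let $\Gamma_u^+$ be the kernel of $\Gamma_u(C^{(i)})\to C^{(i)}$. The obstructions to lifting lie in $H_{-1}\operatorname{Hom}_Q(G^{(i)},\Gamma^+_u)$, and they are compatible as $u$ increases.

The colimit of the $\Gamma_u^+$ is a bounded complex in degrees $\ge0$. Its terms are sums of modules $Q[1/t_J]$ with $J\neq\varnothing$. By §4.1, $\operatorname{Hom}_Q(G^{(i)},Q[1/t_J])$ has homology only in degree 0. So the colimit of the obstruction groups is zero, and a lift exists for large $u$.

Now increase $u$ by one. This multiplies every component with $J\ne\varnothing$ by $t_J\in\mathfrak m$. ∎

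The module $\omega$ is the injective hull of $k$ over $A$. So we can choose exact sequences of finite $A$-modules
$$0\to X_i\to I_i^0\to\dots\to I_i^\ell\to0$$
in which $I_i^m$ is a direct sum of copies of $\omega$ for $m<\ell$. Let $\mathcal E^{(i)}=C^{(i)}\otimes_Q\widetilde I_i^{\,\bullet}$, regarded as a complex of dg $\widetilde A$-modules with terms
$$\mathcal E^{(i)}_j=\bigoplus_mC^{(i)}_{j+m}\otimes_Q\widetilde I_i^{\,m}.$$
For $j\ge1$, the term $\mathcal E_j^{(i)}$ is a direct sum of copies of $\widetilde\omega$.

Take $u$ as in Lemma 4. Let $N=\bigoplus_i\Gamma_u(\mathcal E^{(i)})$, with $\mathcal H$ acting through $\varphi$. Define $\lambda$ as the composite
$$\mathcal I\to\bigoplus_iG^{(i)}\otimes\widetilde X_i\xrightarrow{\ \hat p_i\otimes1\ }\bigoplus_i\Gamma_u(C^{(i)}\otimes\widetilde X_i)\to N .$$
It is $\mathcal H$-linear because $\mathfrak c$ kills both $X_i$. Put $\mathcal R=\mathcal R(\lambda)$. As a $Q$-complex it is finite free, possibly with terms in negative degrees.

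**Lemma 5.** *$\mathcal R$ has homology only in degree 0.*

*Proof.* We know this for $\mathcal H/\mathcal I$, so it suffices to prove it for $\Gamma_u(\mathcal E^{(i)})$. Filter this complex by $j$.

For $j\ge1$, the $j$-th layer is a sum of copies of $\widetilde\omega\otimes L_{j,u}$, shifted up by $j$. The sequence $t_1,\dots,t_j$ is regular on $\omega_Q$. So this layer has homology only in degree 0.

The subcomplex with $j\le0$ is quasi-isomorphic to the part in degrees $\le0$ of the complex $C^{(i)}\otimes(I_i^\bullet)_Q$. So it has no homology in positive degrees. In negative degrees its homology is that of $C^{(i)}\otimes(X_i)_Q$, which is zero there. ∎

### 4.4 Proof of Theorem C

Let $R=H_0(\mathcal R)$. It is finite over $Q$ and is a nilpotent extension of $U_Q$, so it is local with residue field $k$. By Lemma 5, the maps $\mathcal R\leftarrow\tau_{\ge0}\mathcal R\to R$ are quasi-isomorphisms of dg $Q$-algebras. Since $\mathcal R$ is finite free over $Q$, the dg algebra $\mathcal R\otimes_Qk$ represents $R\otimes_Q^{\mathbf L}k$.

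By (6),
$$N\otimes_Qk=\Big(\bigoplus_i\operatorname{Tot}\mathcal E^{(i)}\otimes_Qk\Big)\oplus N',$$
where $N'$ is a finite direct sum of shifts of $K(\omega)$. By Lemma 4, $\lambda\otimes k$ is $\lambda_0\otimes k$ followed by the inclusion of $N_0\otimes_Q k$ into the first summand. That inclusion is a quasi-isomorphism, since $K(-)$ is exact. Using (5), we obtain a quasi-isomorphism of dg algebras
$$\big((\mathcal D\otimes_Qk)\otimes k\langle h\rangle\big)\ltimes N'\ \longrightarrow\ \mathcal R\otimes_Qk .\tag{7}$$
By (4), the action on $N'$ factors through the quotient $K(U)\otimes k\langle h\rangle$, with $h$ acting as $\eta$.

Choose a graded subspace $\mathcal Z\subseteq\Lambda^{\ge1}\otimes\mathfrak n^{\rho+1}U$ that maps isomorphically onto $H_{>0}(U)$. Then $k\oplus\mathcal Z\to K(U)$ is a quasi-isomorphism of dg algebras. The subspace $\mathcal Z$ acts as zero on $N'$, because $\mathfrak n^{\rho+1}A=0$.

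The homology of $N'$ is free over $k\langle h\rangle$. Choosing cycles that represent a basis gives a graded vector space $W$ and a quasi-isomorphism
$$W\otimes k\langle h\rangle\to N'$$
of dg modules over $(k\oplus\mathcal Z)\otimes k\langle h\rangle$. Restriction along a quasi-isomorphism of dg algebras is an equivalence of derived categories. So these two modules are also quasi-isomorphic over $K(U)\otimes k\langle h\rangle$, where $K(U)$ acts on $W$ through its augmentation.

The source of (7) is therefore quasi-isomorphic, as a dg algebra, to
$$F\otimes k\langle h\rangle,\qquad F=(\mathcal D\otimes_Qk)\ltimes W .$$
Finally, $W$ lies in non-negative degrees because it embeds in $\operatorname{Tor}^Q(R,k)$. ∎

## 5. Proof of Theorem A

Take $R$ as in Theorem C. Lift a minimal generating set of the maximal ideal of $R/\mathfrak mR$ to obtain a surjection $Q[[w]]\to R$. Let $Q[[w]][\Xi]\to R$ be its minimal model [A3, §7.2]. By minimality of $w$ and of the model,
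$$\partial\Xi\subseteq(\mathfrak m)+(w,\Xi)^2 .$$
Thus $k[[w]][\Xi]$ has decomposable differential, and it represents $R\otimes^{\mathbf L}_Qk$. By Theorem C and (F1),
$$\pi^*(k[[w]][\Xi])\cong\pi^*(F)\times k\zeta,\qquad\deg\zeta=d+1 .$$
Here any intermediate dg algebra with terms in negative degrees is replaced by its truncation $\tau_{\ge0}$.

Let $Q'=k[[b_1,\dots,b_{n+\ell}]]$, made a finite flat $Q$-algebra by $a_i\mapsto b_i^3$. Put $R'=R\otimes_QQ'$. This is a complete noetherian local ring with residue field $k$. Flat base change gives a quasi-isomorphism
$$k[[b,w]][\Xi]\to R'.$$
Since $\mathfrak m$ maps into $(b)^3$, the differential of this model is decomposable. Its quadratic part is that of $k[[w]][\Xi]$ and does not involve the $b_i$. By (F1),
$$\pi^*(R')\cong\mathfrak a\times\pi^*(F)\times k\zeta,$$
where $\mathfrak a$ is abelian and concentrated in degree 1. This proves Theorem A, with $\mathfrak g=\mathfrak a\times\pi^*(F)$. ∎
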